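\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\vac}{\mathsf{vac}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\stmt}[1]{\medskip\noindent\textbf{#1}\ }
\newcommand{\prf}{\smallskip\noindent\textit{Proof.}\ }
\newcommand{\fin}{\hfill$\square$\medskip}

\begin{document}
\title{On the Mumford Relations for Hilbert Schemes of Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The cohomology ring of the Hilbert scheme of $n$ points on a smooth projective surface $S$ is generated by tautological classes. The Ext groups between ideal sheaves of colengths $n$ and $m$ form a virtual bundle of rank $n+m$ whose higher Chern classes vanish. This gives relations among the generators, analogous to those of Mumford for vector bundles on a curve. We prove that these relations are complete for every $S$ and every $n$.

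With rational coefficients it is enough to take $m\le n+1$, or a single Chern class for one large $m$, and we write the relations as explicit iterated residues. If $H_1(S,\bZ)=0$ we obtain a presentation over $\bZ$. In particular this describes the integral Chow ring of the Hilbert scheme of $\mathbb{P}^2$.
\end{abstract}

\tableofcontents

\section{Introduction}

The cohomology of a moduli space is usually studied in two steps. The universal family supplies generators, and one then looks for a geometric source of all relations among them. The model is the Grassmannian, where the relations say that the quotient bundle has no Chern classes above its rank. Mumford conjectured that relations of the same kind are complete for rank two bundles on a curve. This was proved by Kirwan \cite{Ki}, and a version for all ranks by Earl and Kirwan \cite{EK}. Such relations have recently been studied for one-dimensional sheaves on the plane \cite{KLMP}.

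For the Hilbert scheme $S^{[n]}$ of points on a surface the first step is well understood. Generators were found by Ellingsrud and Str{\o}mme for $\mathbb{P}^2$ \cite{ES2} and by Li, Qin and Wang for all surfaces \cite{LQW1}. Integral generators for Poisson surfaces are due to Markman \cite{Ma}. The ring has been described implicitly for $\mathbb{P}^2$ in \cite{ES2}, through symmetric groups when the canonical class is trivial \cite{LS1,LS2}, and through operators on the Fock space in general \cite{Le,CG}. The stability theorem of \cite{LQW2} allows one to index the relations by Nakajima monomials. To our knowledge, the analogue of Mumford's conjecture has remained open, even for $\mathbb{P}^2$. The purpose of this paper is to prove it.

Let $S$ be a smooth connected complex projective surface. Put $H=H^\bullet(S,\bQ)$ and $K=c_1(\omega_S)$. Let $\bD$ be the free graded commutative $\bQ$-algebra on symbols
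$$
t_k(\gamma),\qquad k\ge2,\quad \gamma\in H,\qquad \deg t_k(\gamma)=2k-4+\deg\gamma ,
$$
which are linear in $\gamma$. The only generator of degree zero is $N=t_2(1)$, and for $n\in\bZ$ we put $\bD_n=\bD/(N-n)$. If $\cI_n\subset\cO$ is the universal ideal sheaf on $S^{[n]}\times S$, there is a homomorphism
\begin{equation}\label{real}
\bD_n\longrightarrow H^\bullet(S^{[n]},\bQ),\qquad t_k(\gamma)\mapsto\int_S\ch_k(\cO/\cI_n)\,\gamma .
\end{equation}
It is surjective, and the problem is to find its kernel $I_n$.

On $S^{[n]}\times S^{[m]}$ consider the virtual bundle of rank $n+m$
$$
\cE_{n,m}=R\Gamma(S,\cO_S)\otimes\cO-R\mathrm{Hom}_S(\cI_n,\cI_m).
$$
By Riemann--Roch its Chern character is the image of the universal expression
\begin{equation}\label{chE}
\ch\cE_m=\int_S\big(\theta^\vee+\theta_m-\theta^\vee\theta_m\big)\td(S),\qquad \theta_m=\ch(\cO/\cI_m).
\end{equation}
Here $\theta=\sum_{k\ge 2}\theta^{(k)}$ is the universal class in $\bD\otimes H$, defined by $\int_S\theta^{(k)}\gamma=t_k(\gamma)$, and $\theta^\vee=\sum(-1)^k\theta^{(k)}$. Thus there are Chern classes $c_k(\cE_m)\in\bD\otimes H^\bullet(S^{[m]})$, with K\"unneth components
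$$
M_k(\alpha)=\int_{S^{[m]}}c_k(\cE_m)\,\alpha\in\bD,\qquad \alpha\in H^\bullet(S^{[m]}).
$$
Carlsson and Okounkov \cite{CO} proved that $c_k(\cE_{n,m})=0$ for $k>n+m$; see also \cite{GT}. We call the elements $M_k(\alpha)$ with $k>n+m$ the \textit{Mumford relations}. We denote by $J_n^m\subset\bD_n$ the ideal which they generate for a fixed $m$.

\stmt{Theorem A.} \textit{For every $S$ and every $n\ge0$ the Mumford relations are complete. More precisely:}
\begin{enumerate}
\item[(i)] \textit{$I_n$ is the linear span of the elements $M_{2m}(\alpha)$ with $m>n$ and $\alpha\in H^\bullet(S^{[m]})$.}
\item[(ii)] \textit{For a single $m>n$, these elements span $I_n$ in all degrees $\le m$. If also $m\ge8n$, then $H^\bullet(S^{[n]},\bQ)$ is the quotient of $\bD_n$ by its generators of degree $>4n$ and by the K\"unneth components of the one class $c_{2m}(\cE_m)$.}
\item[(iii)] \textit{We have}
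$$
\boxed{\ H^\bullet(S^{[n]},\bQ)=\bD_n\big/\big(J_n^0+J_n^1+\dots+J_n^{n+1}\big)\ }
$$
\textit{and the same holds with any $n+2$ consecutive values of $m$.}
\end{enumerate}

Now assume that $H_1(S,\bZ)=0$. Choose a basis $F_0,\dots,F_s$ of the topological $K$-group $K^0(S)$ in which $F_0$ is the class of a point. Let $x_{a,k}\in\bD$ be the $k$-th Chern class of the character $v_a=\int_S\theta\,\ch(F_a)\td(S)$. On $S^{[n]}$ it becomes $c_k$ of the tautological class $F_a^{[n]}$. One has $x_{0,1}=0$, and the other $x_{a,k}$, $k\ge1$, freely generate $\bD_n$. Let $\bD_n^\bZ$ be the polynomial ring which they generate over $\bZ$.

\stmt{Theorem B.} \textit{Let $H_1(S,\bZ)=0$. The elements $M_{2m}(\alpha)$ with $\alpha\in H^\bullet(S^{[m]},\bZ)$ lie in $\bD_n^\bZ$, and}
$$
\boxed{\ H^\bullet(S^{[n]},\bZ)=\bD_n^\bZ\big/\,\mathrm{Span}_\bZ\big\{M_{2m}(\alpha):\ m>n,\ \alpha\in H^\bullet(S^{[m]},\bZ)\big\}\ }
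$$

\medskip
For $S=\mathbb{P}^2$ the left side is also the integral Chow ring, by the cell decomposition of \cite{ES1}.

The proofs treat $n$ as a variable. The class $c_{2m}(\cE_{n,m})$ vanishes for $n<m$ and is the diagonal for $n=m$. So its K\"unneth components behave like the binomial coefficients $\binom{n}{m}$ in Newton's interpolation formula. We show that they form a basis of $\bD$, which gives (i), (ii) and Theorem B. Obtaining generators from such a formula for the diagonal is the method of \cite{ES2,Be,Ma}; here it gives the relations as well. For (iii) we show that adding a point carries $J_{n-1}^m$ into $J_n^m+J_n^{m+1}$. The action of Hecke correspondences on a free algebra of tautological classes was studied in \cite{MMSV}, and their commutation with Ext classes in \cite{Ne}. We prove below everything that we need about both.

Section \ref{sHilb} collects the known facts on Hilbert schemes. In section \ref{sHecke} we lift the Hecke operators to $\bD$ and recover the stability theorem of \cite{LQW2} in a convenient form. Section \ref{sExt} contains the exchange relation between Hecke operators and Ext classes, and the interpolation basis. Theorems A and B are proved in section \ref{sComp}. In section \ref{sRes} we compute the relations explicitly.

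\section{Hilbert Schemes}\label{sHilb}

Cohomology has rational coefficients unless stated otherwise. Tensor products of algebras are graded commutative. All integrals are over fibres of even real dimension, so they introduce no signs.

\subsection{The Fock space}

Let
$$
\cF=\bigoplus_{n\ge0}H^\bullet(S^{[n]}),\qquad \widehat\cF=\prod_{n\ge0}H^\bullet(S^{[n]}),
$$
and let $\vac\in H^0(S^{[0]})$ be the unit. The creation operators $q_k(\gamma)$, $k\ge1$, of Nakajima and Grojnowski \cite{Na,Gr} supercommute. The operator $q_k(\gamma)$ raises $n$ by $k$ and the cohomological degree by $2k-2+\deg\gamma$.

Fix a homogeneous basis of $H$ which contains $1$ and the class $\pt$ of a point. For a monomial $q_\tau=q_{k_1}(\gamma_1)\cdots q_{k_l}(\gamma_l)$ in basis elements put
$$
|\tau|=\sum k_i,\qquad l(\tau)=l,\qquad p(\tau)=\#\{i:\gamma_i=\pt\}.
$$
We call $\tau$ \textit{reduced} if $q_1(1)$ is not a factor of $q_\tau$. The vectors $q_\tau\vac$ form a basis of $\cF$, with the usual convention that odd factors are not repeated. The sequence of units of the rings $H^\bullet(S^{[n]})$ is
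$$
\one=e^{q_1(1)}\vac\in\widehat\cF .
$$

\subsection{The nested Hilbert scheme}

Let $T_m$ be the smooth variety of pairs $Z\subset Z'$ of subschemes of lengths $m$ and $m+1$. It has maps
$$
\phi:T_m\to S^{[m]},\qquad \psi:T_m\to S^{[m+1]},\qquad \rho:T_m\to S,
$$
where $\rho$ gives the point at which $Z$ and $Z'$ differ. Let $\ell$ be the first Chern class of the line bundle with fibre $I_Z/I_{Z'}$. The \textit{Hecke operators} are
$$
e_k(\gamma)\,\alpha=\psi_*\big(\ell^k\cdot\rho^*\gamma\cdot\phi^*\alpha\big),\qquad k\ge0 .
$$
Then $e_0(\gamma)=q_1(\gamma)$. If $\mathsf d$ is multiplication by $c_1(\cO^{[n]})$, then $[\mathsf d,e_k(\gamma)]=e_{k+1}(\gamma)$. We use two theorems of Lehn \cite{Le}:
\begin{equation}\label{L1}
[e_1(1),q_k(\gamma)]=-k\,q_{k+1}(\gamma),
\end{equation}
and, for a line bundle $L$ on $S$,
\begin{equation}\label{L2}
\sum_n c(L^{[n]})=\exp\Big(\sum_{k\ge1}\frac{(-1)^{k-1}}{k}\,q_k\big(1+c_1(L)\big)\Big)\vac .
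\end{equation}
By (\ref{L1}), $q_k(\gamma)$ is a linear combination of words of length $k$ in the Hecke operators.

We also use the two pushforward formulas
\begin{equation}\label{push0}
\begin{aligned}
(\phi,\rho)_*\ell^k&=(-1)^kc_k(-\cI_m),\\
(\psi,\rho)_*\ell^k&=(-1)^kc_{k+2}(\cI_{m+1}\otimes\omega_S^{-1}).
\end{aligned}
\end{equation}
The first is \cite[Lemma 1.1]{EGL}, and both can be found in \cite{MN}.

\subsection{Chern series}

Let $\xi=\sum\xi^{(k)}$ be a formal Chern character with $\deg\xi^{(k)}=2k$ and rank $\xi^{(0)}=r\in\bZ$. Put
$$
c_u(\xi)=\sum_{k\ge0}c_k(\xi)u^{r-k}=u^r\exp\Big(\sum_{k\ge1}(-1)^{k-1}(k-1)!\,\xi^{(k)}u^{-k}\Big).
$$
Then
$$
c_u(\xi+\eta)=c_u(\xi)c_u(\eta),\qquad c_u(e^a\xi)=c_{u+a}(\xi),\qquad c_u(\xi^\vee)=(-1)^rc_{-u}(\xi).
$$
The variables $u,z,w$ have degree $2$, and $\Res_z$ denotes the coefficient of $z^{-1}$. We need the series
$$
Y(z)=c_z(1-\theta^\vee)=z+\theta^{(2)}z^{-1}+\dots,\qquad Y_m(z)=c_z(1-\theta_m^\vee).
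$$
Their coefficients lie in $\bD\otimes H$ and in $H^\bullet(S^{[m]})\otimes H$ respectively. For a polynomial $g$, formulas (\ref{push0}) become
\begin{equation}\label{push}
(\phi,\rho)_*g(\ell)=\Res_z\frac{g(z)}{Y_m(z)},\qquad (\psi,\rho)_*g(\ell)=\Res_z\, g(z)\,Y_{m+1}(z+K).
\end{equation}

We regard $f\in\bD$ as a polynomial function of $\theta$. If $B$ is a graded algebra and $\xi=\sum_{k\ge2}\xi^{(k)}$ is a character with coefficients in $B\otimes H$, then $f(\xi)\in B$ is obtained by the substitution $t_k(\gamma)\mapsto\int_S\xi^{(k)}\gamma$.

Let $\delta=\ch(\cO_\Delta)\in H\otimes H$, viewed as the character of a variable point $x\in S$. For $\eta\in H$ we have
\begin{equation}\label{delta}
\int_S\delta\,\eta\td(S)=\eta,\qquad \int_S\delta^\vee\eta\td(S)=e^{-K}\eta ,
\end{equation}
where the right sides are classes on the copy of $S$ which carries $x$. On $T_m\times S$, with $x$ given by $\rho$,
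\begin{equation}\label{add}
\psi^*\theta_{m+1}=\phi^*\theta_m+e^\ell\delta .
\end{equation}
In the formulas below $K$, $\gamma$, $Y$ and $Y_m$ are always taken on the copy of $S$ which carries $x$.

\section{Hecke operators}\label{sHecke}

\subsection{Action on tautological classes}

Let $r:\bD\to\widehat\cF$ send $f$ to the sequence of classes $f(\theta_n)$, $n\ge0$.

\stmt{Definition.} For $f\in\bD$ put
\begin{equation}\label{hat}
\hat e_k(\gamma)f=\int_S\gamma\,\Res_z\,z^k\,Y(z+K)\,f(\theta-e^z\delta).
\end{equation}

Here $f(\theta-e^z\delta)\in(\bD\otimes H)[z]$. The substitution sends $N$ to $N-1$, so $\hat e_k(\gamma)$ induces a map $\bD_{n-1}\to\bD_n$ for every $n\in\bZ$. By (\ref{add}) and the second formula in (\ref{push}),
\begin{equation}\label{inter}
r\circ\hat e_k(\gamma)=e_k(\gamma)\circ r .
\end{equation}
On $S^{[0]}$ both sides vanish, since there $Y(z+K)=z+K$.

\stmt{Proposition 1.} \textit{The words in the operators $\hat e_k(\gamma)$, applied to $1$, span $\bD$.}

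\prf Let $V$ be their span. A generator $t=t_j(\gamma')$ satisfies $t(\theta-e^z\delta)=t-t(e^z\delta)$ with $t(e^z\delta)\in H[z]$. So the supercommutator of multiplication by $t$ with $\hat e_k(\gamma)$ is a linear combination of Hecke operators. It follows that $tV\subset V$ as soon as $t\in V$.

Suppose that all generators $t_j(\gamma')$ with $j<k$ lie in $V$. Then $V$ contains the algebra which they generate. Modulo this algebra, (\ref{hat}) gives
$$
\hat e_{k-2}(\gamma)\,1\equiv(k-1)!\,t_k(\gamma).
$$
So $t_k(\gamma)\in V$. By induction $V$ contains all generators, and $V=\bD$.\fin

\subsection{Stable cohomology}

Put $A_\tau=q_\tau\one\in\widehat\cF$. These elements form a basis of $\cA=e^{q_1(1)}\cF$. Let $N$ act on $H^\bullet(S^{[n]})$ by $n$. Then
\begin{equation}\label{NA}
q_1(1)A_\tau=(N-|\tau|)A_\tau .
\end{equation}
Thus $\cA$ is a free $\bQ[N]$-module with basis the reduced $A_\tau$. The next statement is a form of the stability theorem of \cite{LQW2}.

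\stmt{Proposition 2.} \textit{The map $r$ is an isomorphism of $\bD$ onto $\cA$.}

\prf By (\ref{L1}),
$$
e^{-q_1(1)}\,\mathsf d\,e^{q_1(1)}=\mathsf d+e_1(1)-\tfrac12q_2(1).
$$
Hence $\mathsf d$ preserves $\cA$. So does $q_1(\gamma)$, and therefore so do all $e_k(\gamma)$. By (\ref{inter}) and Proposition 1 the image of $r$ lies in $\cA$. It equals $\cA$ because each $q_k(\gamma)$ is a combination of words in the Hecke operators.

The generator $t_{k+1}(\gamma)$ and the operator $q_k(\gamma)$ have the same degree. So in each degree $\bD$ and $\cA$ are free $\bQ[N]$-modules of the same finite rank. A surjection between such modules is injective.\fin

From now on we identify $\bD$ with $\cA$.

\stmt{Corollary 3.} \textit{The reduced $A_\tau$ form a basis of $\bD_n$. The map (\ref{real}) is surjective, and those reduced $A_\tau$ with $|\tau|>n$ form a basis of $I_n$. Moreover, $I_n$ is contained in the span of the images of the maps $\bD_{-1}\to\bD_n$ given by words of length $n+1$ in the operators $\hat e_k(\gamma)$.}

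\prf On $S^{[n]}$ the class $A_\tau$ vanishes if $|\tau|>n$, and equals
$$
q_\tau\, q_1(1)^{n-|\tau|}\vac/(n-|\tau|)!
$$
otherwise. The latter vectors, for reduced $\tau$, form a basis of $H^\bullet(S^{[n]})$. For the last claim, $A_\tau$ is a combination of words of length $|\tau|\ge n+1$ applied to $1$.\fin

\section{Ext classes}\label{sExt}

\subsection{The exchange relation}

For $n\in\bZ$ and $m\ge0$ put
$$
R_{n,m}(u)=\sum_{k\ge0}c_k(\cE_m)\,u^{n+m-k},
$$
a series with coefficients in $\bD_n\otimes H^\bullet(S^{[m]})$. The ideal $J_n^m$ is generated by the K\"unneth components of its coefficients at negative powers of $u$.

By (\ref{chE}) and (\ref{delta}), adding $e^\ell\delta$ to $\theta_m$ adds $e^\ell(1-\theta^\vee)$ to $\ch\cE_m$. Subtracting $e^z\delta$ from $\theta$ subtracts $e^{-z-K}(1-\theta_m)$. Therefore
\begin{align}
\psi^*R_{n,m+1}(u)&=\phi^*R_{n,m}(u)\cdot Y(u+\ell),\label{rec1}\\
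R_{n-1,m}(u)\big|_{\theta\to\theta-e^z\delta}&=-\frac{R_{n,m}(u)}{Y_m(z+K-u)} ,\label{rec2}
\end{align}
where the right sides are expanded in $u^{-1}$.

\stmt{Proposition 4.} \textit{Let $f\in\bD_{n-1}$, $\gamma\in H$ and $\alpha\in H^\bullet(S^{[m]})$ be homogeneous, and let $k\ge0$. Put}
$$
g(w)=\gamma\,(w-K)^k\,f(\theta-e^{w-K}\delta)\,\alpha .
$$
\textit{Let $P(u)$ be the coefficient of $w^{-1}$ in the expansion of $g(w)Y(w)/Y_m(w-u)$ at $w=\infty$. Then $P(u)$ is a polynomial in $u$, and}
\begin{equation}\label{exch}
\boxed{\ \begin{aligned}
&\hat e_k(\gamma)\Big(f\int_{S^{[m]}}R_{n-1,m}(u)\,\alpha\Big)\\
&\qquad=\int_{T_m}g(u+\ell)\,\psi^*R_{n,m+1}(u)-\int_{S^{[m]}\times S}P(u)\,R_{n,m}(u)
\end{aligned}\ }
\end{equation}

\prf The function $\Phi(w)=g(w)Y(w)/Y_m(w-u)$ takes values in the graded algebra $\bD_n\otimes H^\bullet(S^{[m]})\otimes H$. Its component in each degree is a rational function of $u$ and $w$, with poles only at $w=0$ and $w=u$. The expansion of $(w-u)^{-i}$ at $w=\infty$ has coefficients polynomial in $u$. Since $\Phi$ is homogeneous, $P(u)$ is a polynomial. By the residue theorem
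$$
P(u)=\Res_{w=0}\Phi+\Res_{w=u}\Phi .
$$
Insert (\ref{rec2}) into (\ref{hat}) and put $w=z+K$. As $K$ is nilpotent, this shift does not change the residue. We find that the left side of (\ref{exch}) equals
$$
-\int_{S^{[m]}\times S}R_{n,m}(u)\Res_{w=0}\Phi .
$$
For the other pole put $w=u+z$. The first formula in (\ref{push}) gives
$$
\Res_{w=u}\Phi=\Res_z\frac{g(u+z)Y(u+z)}{Y_m(z)}=(\phi,\rho)_*\big(g(u+\ell)\,Y(u+\ell)\big).
$$
By (\ref{rec1}), the integral of $R_{n,m}(u)\Res_{w=u}\Phi$ is the first term on the right of (\ref{exch}).\fin

\stmt{Corollary 5.} \textit{For all $n\in\bZ$ and $m\ge0$ we have $\hat e_k(\gamma)\,J_{n-1}^m\subset J_n^m+J_n^{m+1}$.}

\prf Take the coefficient of a negative power of $u$ in (\ref{exch}). The elements $\hat e_k(\gamma)(\cdots)$ obtained on the left span $\hat e_k(\gamma)J_{n-1}^m$. Both $\psi_*g(u+\ell)$ and $P(u)$ are polynomials in $u$. So only coefficients of $R_{n,m+1}$ and $R_{n,m}$ at negative powers of $u$ occur on the right.\fin

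\subsection{Commutation with the creation operators}

For $\alpha\in H^\bullet(S^{[m]})$ let $W(u)\alpha$ be the element of $\widehat\cF((u^{-1}))$ whose component on $S^{[n]}$ is $\int_{S^{[m]}}c_u(\cE_{n,m})\alpha$. The following relation is part of the vertex operator formula of \cite{CO}. We derive it from (\ref{exch}) in order to fix the normalization.

\stmt{Proposition 6.} \textit{For all $k\ge1$ and $\gamma\in H$,}
\begin{equation}\label{Wq}
W(u)\,q_k(\gamma)=\Big(q_k(\gamma)+u\int_S\gamma\Big)W(u).
\end{equation}

\prf At $w=\infty$ we have
$$
\frac{Y(w)}{Y_m(w-u)}=1+\frac uw+\frac{u^2+\theta^{(2)}-\theta_m^{(2)}}{w^2}+\dots
$$
Take $f=1$ in (\ref{exch}) and restrict to $S^{[n]}$. For the operator $\hat e_0(\gamma)$ we get $P=u\gamma\alpha$, which gives (\ref{Wq}) for $k=1$. For the operator $\hat e_1(1)$ we get
$$
P=\big(u^2-uK+\theta^{(2)}-\theta_m^{(2)}\big)\alpha,
$$
whose integral over $S$ is $(n-m)\alpha$. With $X=e_1(1)+N$, this reads
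$$
X\,W=W\,X',\qquad X'=X+u\,q_1(1)-q_1(K).
$$
By (\ref{L1}),
$$
[X',q_k(\gamma)]=[X,q_k(\gamma)]=k\big(q_k(\gamma)-q_{k+1}(\gamma)\big).
$$
If (\ref{Wq}) holds for $k$, then $W[X',q_k(\gamma)]=[X,q_k(\gamma)]W$. So $W$ commutes with $q_k(\gamma)-q_{k+1}(\gamma)$, and (\ref{Wq}) holds for $k+1$.\fin

By Serre duality $\cE_{n,0}=(\omega_S^{[n]})^\vee$, which is a vector bundle of rank $n$. Hence every component of $W(u)\vac$ is a polynomial in $u$. By (\ref{Wq}) the same is true of $W(u)\alpha$ for all $\alpha$. This recovers the vanishing theorem of \cite{CO}:
\begin{equation}\label{JI}
J_n^m\subset I_n\qquad(n,m\ge0).
\end{equation}

\subsection{The interpolation basis}

Define $\mathsf M:\cF\to\bD$ by $\mathsf M(\alpha)=M_{2m}(\alpha)$ for $\alpha\in H^\bullet(S^{[m]})$. This map preserves the cohomological degree.

\stmt{Proposition 7.}
\begin{enumerate}
\item[(a)] \textit{If $\alpha\in H^\bullet(S^{[m]})$, then $\mathsf M(\alpha)$ vanishes on $S^{[n]}$ for $n<m$ and restricts to $\alpha$ on $S^{[m]}$.}
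\item[(b)] \textit{$\mathsf M(q_\tau\vac)-A_\tau$ is a finite linear combination of elements $A_{\tau'}$ with $p(\tau')<p(\tau)$.}
\item[(c)] \textit{$\mathsf M:\cF\to\bD$ is an isomorphism of vector spaces.}
\end{enumerate}

\prf Let $C_j\in\widehat\cF$ be the sequence of classes $c_j((\omega_S^{[n]})^\vee)$. Then $C_0=\one$, and $C_j$ vanishes on $S^{[n]}$ for $n<j$. By (\ref{L2}), $C_j$ is a finite combination of elements $A_{\tau'}$ with $p(\tau')=0$.

Let $|\tau|=m$. By (\ref{Wq}),
$$
W(u)\,q_\tau\vac=\sum_\sigma u^{l(\sigma)}\,q_{\tau\setminus\sigma}\,W(u)\vac ,
$$
where $\sigma$ runs over the subsets of those factors of $q_\tau$ which are labelled by $\pt$. On $S^{[n]}$ the class $\mathsf M(q_\tau\vac)$ is the coefficient of $u^{n-m}$. In the term $\sigma$ the relevant component of $W(u)\vac$ lives on $S^{[n-m+|\sigma|]}$, where $C_j$ comes with the power $u^{n-m+|\sigma|-j}$. Therefore
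\begin{equation}\label{newton}
\mathsf M(q_\tau\vac)=\sum_\sigma q_{\tau\setminus\sigma}\,C_{|\sigma|+l(\sigma)} .
\end{equation}
The term $\sigma=\emptyset$ is $A_\tau$. Every other term vanishes on $S^{[n]}$ unless $n\ge m+l(\sigma)>m$, and has fewer labels $\pt$. This proves (a) and (b). Part (c) follows from (b) by induction on $p(\tau)$.\fin

\section{Completeness of the relations}\label{sComp}

\subsection{Rational coefficients}

\noindent\textit{Proof of Theorem A.} (i) The elements in question lie in $I_n$ by (\ref{JI}), since $2m>n+m$. Conversely, let $f\in I_n$ and choose a lift $\tilde f\in\bD$. The element
$$
h=\binom Nn\tilde f
$$
is another lift of $f$, and it vanishes on $S^{[j]}$ for all $0\le j\le n$. By Proposition 7(c) it is a finite sum $h=\sum_m\mathsf M(\alpha_m)$ with $\alpha_m\in H^\bullet(S^{[m]})$. By Proposition 7(a),
\begin{equation}\label{tri}
h|_{S^{[j]}}=\alpha_j+\sum_{m<j}\mathsf M(\alpha_m)|_{S^{[j]}} .
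\end{equation}
Hence $\alpha_0=\dots=\alpha_n=0$, which proves (i).

\smallskip
(ii) Fix $m>n$ and let $V\subset I_n$ be the image of $H^\bullet(S^{[m]})$ under $\mathsf M$. By Corollary 3 we must show that $A_\tau\in V$ whenever $\tau$ is reduced, $|\tau|>n$ and $\deg A_\tau\le m$. We use induction on $p(\tau)$.

Each factor $q_k(\gamma)\ne q_1(1)$ has degree at least $k$. So $s=m-|\tau|\ge0$. By Proposition 7(b) and (\ref{NA}), in $\bD_n$ we have
$$
\mathsf M\big(q_1(1)^sq_\tau\vac\big)=\prod_{i=0}^{s-1}(n-|\tau|-i)\cdot A_\tau+\sum_{\tau'}b_{\tau'}A_{\tau'} ,
$$
where each $\tau'$ is reduced, $\deg A_{\tau'}=\deg A_\tau$ and $p(\tau')<p(\tau)$. The left side and $A_\tau$ lie in $I_n$. So by Corollary 3 only terms with $|\tau'|>n$ occur, and they lie in $V$ by induction. The product is nonzero because $|\tau|>n$. Thus $A_\tau\in V$.

Now let $m\ge8n$, and let $Q$ be the quotient described in (ii). It surjects onto $H^\bullet(S^{[n]})$, and we have just shown that this map is bijective in degrees $\le m$. In particular $Q$ vanishes in degrees $d$ with $4n<d\le8n$. Every monomial of degree $>4n$ in generators of degree $\le4n$ has a divisor whose degree lies in this range. So $Q$ vanishes in all degrees $>4n$, and $Q=H^\bullet(S^{[n]})$.

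\smallskip
(iii) Fix $m_0\ge0$. Formulas (\ref{newton}) and (\ref{NA}), applied to the unit $q_1(1)^{m_0}\vac/m_0!$ of $H^\bullet(S^{[m_0]})$, give
$$
\int_{S^{[m_0]}}c_{2m_0}(\cE_{m_0})=\binom N{m_0}.
$$
In $\bD_{-1}$ this element equals $(-1)^{m_0}$. It lies in $J_{-1}^{m_0}$, because $2m_0>m_0-1$. Hence $J_{-1}^{m_0}=\bD_{-1}$. By Corollary 5, every word of length $n+1$ in the operators $\hat e_k(\gamma)$ maps $\bD_{-1}$ into
$$
J_n^{m_0}+J_n^{m_0+1}+\dots+J_n^{m_0+n+1}.
$$
By Corollary 3 this sum contains $I_n$. The opposite inclusion is (\ref{JI}).\fin

\subsection{Integral coefficients}

Let $H_1(S,\bZ)=0$. Then $H^\bullet(S,\bZ)$ is torsion free and concentrated in even degrees. We use a theorem of Totaro \cite{To}: if a smooth complex projective surface has torsion free integral cohomology, then so do all its Hilbert schemes of points. So $H^\bullet(S^{[m]},\bZ)$ is a lattice in $H^\bullet(S^{[m]})$.

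The group $K^0(S)$ is free, and the pairing $\chi(F\otimes F')$ on it is unimodular. The class of a point has $\chi=1$, so it can be taken as the first vector $F_0$ of a basis. Let $F^0,\dots,F^s$ be the dual basis. Then
\begin{equation}\label{kun}
\theta=\sum_av_a\ch(F^a).
\end{equation}
The classes $\ch(F_a)\td(S)$ form a basis of $H$, and $v_0^{(1)}=0$ because $\theta^{(1)}=0$. Hence the $v_a^{(k)}$ with $k\ge1$ and $(a,k)\ne(0,1)$ freely generate $\bD_n$. The same is then true of the $x_{a,k}$, as claimed in the introduction. In $\bD_n$ the character $v_a$ has the integer rank $n\operatorname{rk}F_a$.

\medskip
\noindent\textit{Proof of Theorem B.} Substituting (\ref{kun}) into (\ref{chE}) we get
$$
\ch\cE_m=\ch(\cO^{[m]})+\sum_av_a^\vee\,\ch(G_a),
$$
where $G_a\in K^0(S^{[m]})$ is the pushforward of $\cI_m\otimes(F^a)^\vee$ along $S$. The Chern classes of a product of two virtual bundles of given ranks are universal polynomials with integer coefficients in the Chern classes of the factors. Hence $c_k(\cE_m)\in\bD_n^\bZ\otimes H^\bullet(S^{[m]},\bZ)$, and $\mathsf M(\alpha)\in\bD_n^\bZ$ for integral $\alpha$.

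The $x_{a,k}$ restrict to integral classes on every $S^{[j]}$. So (\ref{real}) maps $\bD_n^\bZ$ to $H^\bullet(S^{[n]},\bZ)$. This map is onto by Proposition 7(a) with $m=n$. Its kernel contains the stated span by (\ref{JI}).

Let $f$ lie in the kernel. Write it as a polynomial with integer coefficients in the $x_{a,k}$, and let $\tilde f\in\bD$ be given by the same polynomial. Then $h=\binom Nn\tilde f$ restricts to an integral class on every $S^{[j]}$. As before, $h=\sum_{m>n}\mathsf M(\alpha_m)$ is a finite sum. If $\alpha_m$ is integral, then so is
$$
\mathsf M(\alpha_m)|_{S^{[j]}}=\int_{S^{[m]}}c_{2m}(\cE_{j,m})\,\alpha_m .
$$
So (\ref{tri}) shows, by induction on $j$, that all $\alpha_j$ are integral. Setting $N=n$ gives $f=\sum_{m>n}\mathsf M(\alpha_m)$ in $\bD_n^\bZ$.\fin

\section{Computation of the relations}\label{sRes}

\subsection{The residue formula}

The definition of $J_n^m$ involves integration over $S^{[m]}$. We now remove it, so that the rational presentation depends only on the ring $H$ and the Chern classes of $S$. On $S^m$ let $\Delta_{ij}$ be the class of the diagonal $x_i=x_j$, and put
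$$
\zeta_{ij}(w)=1-\frac{\Delta_{ij}}{w^2-Kw+c_2(S)} .
$$
The classes $K$ and $c_2(S)$ may be taken on either factor. By Riemann--Roch for the diagonal embedding, $\zeta_{ij}(w)=c_w(\ch(\cO_{\Delta_{ij}})^\vee)$. Let $Y^{(i)}$ denote the series $Y$ placed on the $i$-th factor.

\stmt{Proposition 8.} \textit{The ideal $J_n^m$ is generated by the coefficients of the negative powers of $u$ in}
\begin{equation}\label{resf}
\boxed{\ R_{n,0}(u)\int_{S^m}\Res_{z_1}\cdots\Res_{z_m}\ \prod_{i=1}^m\gamma_i\,z_i^{k_i-1}\,Y^{(i)}(u+z_i)\prod_{i<j}\zeta_{ij}(z_j-z_i)\ }
\end{equation}
\textit{for all $k_i\ge0$ and $\gamma_i\in H$. Here $\gamma_i$ is placed on the $i$-th factor, $R_{n,0}(u)=c_u\big(\int_S\theta^\vee\td(S)\big)$, and the integrand is expanded in the region $|u|\gg|z_m|\gg\dots\gg|z_1|$.}

\prf By (\ref{L1}) the vectors $\alpha=e_{k_m}(\gamma_m)\cdots e_{k_1}(\gamma_1)\vac$ span $H^\bullet(S^{[m]})$. For a polynomial function $f$ of a character, (\ref{add}) and (\ref{push}) give
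$$
\int_{S^{[j]}}f(\theta_j)\,e_k(\gamma)\beta=\int_{S^{[j-1]}\times S}\Res_z\frac{z^k\,f(\theta_{j-1}+e^z\delta)}{Y_{j-1}(z)}\,\gamma\,\beta .
$$
After integration over $S$, the factor multiplying $\beta$ is again a polynomial function of $\theta_{j-1}$. So we can apply this formula $m$ times to $\int_{S^{[m]}}R_{n,m}(u)\alpha$. In the result $\theta_j$ is replaced by $\sum_{i\le j}e^{z_i}\delta_i$, where $\delta_i$ is the character of the point $x_i$. Under this substitution
$$
\frac1{Y_{j-1}(z_j)}\ \mapsto\ \frac1{z_j}\prod_{i<j}\zeta_{ij}(z_j-z_i),\qquad R_{n,m}(u)\ \mapsto\ R_{n,0}(u)\prod_iY^{(i)}(u+z_i),
$$
the second by the computation which gave (\ref{rec1}). We obtain (\ref{resf}), up to the sign coming from the order of the $\gamma_i$.\fin

\subsection{Examples}

For $m=0$ the Mumford relations are $c_k(\omega_S^{[n]})=0$ for $k>n$. For $m=1$ they say that
$$
c_k\big(\omega_S^{[n]}+\cI_n\big)=0\quad\text{on }S^{[n]}\times S,\qquad k>n+1 .
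$$
For $m=2$ take homogeneous $\gamma,\gamma'$ of degree less than $4$. Then only $\sigma=\emptyset$ contributes to (\ref{newton}), and (\ref{hat}) and (\ref{L1}) give
$$
\begin{aligned}
M_4\big(q_1(\gamma)q_1(\gamma')\vac\big)&=t_2(\gamma)t_2(\gamma')-t_2(\gamma\gamma'),\\
M_4\big(q_2(\gamma)\vac\big)&=t_2(K\gamma)-2t_3(\gamma).
\end{aligned}
$$
These are relations on $S^{[1]}=S$. The first says that $\gamma\mapsto t_2(\gamma)$ is multiplicative. The second reflects the expansion $\ch(\cO_\Delta)=[\Delta](1+K/2+\dots)$.

The presentations obtained here are not minimal. We do not know whether the single ideal $J_n^{n+1}$ already equals $I_n$, or whether Theorem A(iii) holds over $\bZ$.

\end{document}
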